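\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{Def}[thm]{Definition}
\newtheorem{Question}{Question}
\newtheorem*{Main Setting}{Main Setting}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\title{The Donaldson--Segal count of special Lagrangians\\ is not a deformation invariant}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The Donaldson--Segal programme predicts that the count of $SU(2)$ Calabi--Yau monopoles is a deformation invariant, and that for large mass it equals a count of special Lagrangians weighted by Fueter sections. We show that these two predictions contradict each other. For infinitely many families of asymptotically conical Calabi--Yau 3-folds, we find all compact special Lagrangian cycles and compute all the weights in the primitive homology class. The count jumps in every family. In one example it drops from $\pm1$ to $0$, and after the jump no sequence of monopoles in the given class can converge smoothly to its abelian limit away from the special Lagrangian.
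\end{abstract}

\section{Introduction and background}

\subsection{Monopoles and the Donaldson--Segal count}

Let $(M,\omega,\Omega)$ be an asymptotically conical (AC) Calabi--Yau 3-fold with link $\Sigma$. A \emph{Calabi--Yau monopole} is a connection $A$ on an $SU(2)$-bundle $P$, together with a Higgs field $\Phi$, such that
\[
F\wedge\omega^2=0,\qquad *\nabla\Phi=F\wedge\re\Omega .
\]
As in \cite{Li}, we assume that $\nabla\Phi\in L^2$ and that $F$ decays quadratically. By \cite{FNO} and \cite[\S1.2]{Li}, $|\Phi|$ then tends to a constant $m$, the \emph{mass}, which we take to be positive. An eigenline bundle of $\Phi$ near infinity defines the \emph{monopole class} $\beta\in H^2(\Sigma,\Z)$. We write
\[
\delta:H^2(\Sigma,\Z)\to H^3_c(M,\Z)\simeq H_3(M,\Z)
\]
for the connecting map. A \emph{special Lagrangian cycle} will mean a compactly supported closed integral 3-current calibrated by $\re\Omega$.

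Donaldson and Segal \cite[\S6.3]{DS} proposed that monopoles of large mass are assembled from three pieces of data:
\begin{itemize}
\item a special Lagrangian $Q$ in the class $\delta\beta$;
\item an abelian monopole on $M\setminus Q$ of class $\beta$, with a Dirac singularity along $Q$;
\item a Fueter section of the resulting bundle over $Q$, whose fibres are moduli spaces of monopoles on the normal 3-planes.
\end{itemize}
We call such a triple, up to gauge, a \emph{Donaldson--Segal configuration}. We follow the description in \cite[\S6.2]{Li}, and recall the charge one case in Section \ref{sect:fueter}.

\begin{Def}
Suppose that every special Lagrangian cycle in the class $\delta\beta$ is a smooth rational homology sphere of multiplicity one. The \emph{Donaldson--Segal count} of $(M,\omega,\Omega,\beta)$ is the number of Donaldson--Segal configurations of class $\beta$, each counted with a sign.
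\end{Def}

Our results hold for every choice of signs. The programme, modelled on Taubes' theorem $SW=Gr$, makes two predictions (see \cite{DS} and the introduction of \cite{Esf}).
\begin{enumerate}
\item[(I)] There is a count of monopoles with fixed topological data, which is unchanged under deformations of the mass and of the Calabi--Yau structure.
\item[(II)] For large mass, this count equals the Donaldson--Segal count.
\end{enumerate}
The evidence so far has been favourable. On the Stenzel manifold $T^*S^3$ there is one special Lagrangian sphere, and Oliveira \cite{Ol} found one invariant monopole for each mass. Li \cite{Li} showed that large mass limits produce special Lagrangian cycles and abelian monopoles. Fadel--Oliveira \cite{FO} studied the Higgs zeros and abelianization in this limit, and Li \cite{Li2} analysed it near a smooth calibrated submanifold. For the second order Yang--Mills--Higgs equation, Badran \cite{Bad} constructed solutions along nondegenerate minimal submanifolds that satisfy a topological admissibility condition.

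Together, (I) and (II) imply that the Donaldson--Segal count is a deformation invariant. The purpose of this paper is to show that it is not.

\subsection{Main results}

\begin{Main Setting}
Fix coprime integers $p,q\geq1$, and put $n=(n_1,n_2,n_3)=(p,q,-p-q)$. Let $\C^*$ act on $(x_1,x_2,x_3,u,v)\in\C^5$ with weights $(n_1,n_2,n_3,-1,1)$, and set
\[
M=M_{p,q}=\{x_1x_2x_3-uv=1\}/\C^* .
\]
This is a smooth simply connected affine 3-fold with $H_2(M,\Z)\simeq H_3(M,\Z)\simeq\Z$. It carries a holomorphic volume form $\Omega$ and a smooth family of AC Calabi--Yau metrics $\omega_a$, $a\in\R$, one in each cohomology class, all with the same asymptotic cone (see Section \ref{sect:manifolds}). We let $\gamma$ be the generator of $H_3(M,\Z)$ on which $\re\Omega$ is positive.
\end{Main Setting}

\begin{thm}\label{mainthm}
The following hold on $M_{p,q}$.
\begin{enumerate}
\item (Special Lagrangians, see Prop.\ \ref{prop:exist}, \ref{prop:classify}) For $a>0$ the class $\gamma$ contains exactly two special Lagrangian cycles $Q_1,Q_2$. For $a<0$ it contains exactly one, $Q_3$. They are smooth embedded lens spaces of multiplicity one, with $|H_1(Q_i,\Z)|=|n_i|$.
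\item (Weights, see Prop.\ \ref{prop:weights}) The classes $\beta$ with $\delta\beta=\gamma$ are indexed by the odd integers $\kappa$, in a way independent of $a$. The submanifold $Q_i$ carries exactly one Donaldson--Segal configuration of class $\beta_\kappa$ if condition $(\ast_i)$ below holds, and none otherwise:
\[
(\ast_1)\ \ p\mid\kappa-q,\qquad
(\ast_2)\ \ q\mid\kappa+p,\qquad
(\ast_3)\ \ (p+q)\mid\kappa-q .
\]
\end{enumerate}
\end{thm}

\begin{cor}\label{maincor}
For every $(p,q)$ there is a monopole class whose Donaldson--Segal count is even for $a>0$ and odd for $a<0$. For $(p,q)=(1,3)$ and $\kappa=9$, the count is $\pm1$ for $a>0$, where it comes from a special Lagrangian 3-sphere, and it is $0$ for $a<0$. In particular, (I) and (II) cannot both be true.
\end{cor}

\begin{proof}
The numbers $p,q,p+q$ are pairwise coprime, so the three conditions have a common solution $\kappa$. Exactly one of these numbers is even, and the corresponding condition forces $\kappa$ to be odd. This $\kappa$ has two configurations for $a>0$ and one for $a<0$. For $(p,q,\kappa)=(1,3,9)$, only $(\ast_1)$ holds.
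\end{proof}

In the second example there are no configurations at all for $a<0$. Hence the jump cannot be removed by a choice of signs, or by sorting the configurations according to a second Chern class. The next theorem shows that the vanishing of the weight is a constraint on actual monopoles, and not an artefact of the definition.

\begin{thm}\label{mainthm:monopoles}
(See Section \ref{sect:monopoles}) Let $Q_i$ be one of the special Lagrangians of $(M,\omega_a)$ in Theorem \ref{mainthm}, and suppose that $(\ast_i)$ fails. Consider monopoles of class $\beta_\kappa$, on arbitrary $SU(2)$-bundles.
\begin{enumerate}
\item The Higgs field of every such monopole vanishes somewhere outside any given tubular neighbourhood of $Q_i$.
\item For small $\epsilon>0$ there is $c>0$ such that, whenever the mass $m$ is large enough,
\[
\sup\{|F|(x):\ \mathrm{dist}(x,Q_i)\geq\epsilon\}\geq c\,m^{5/4}.
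\]
\item No sequence of such monopoles converges in $C^\infty_{loc}(M\setminus Q_i)$ to the singular abelian monopole of class $\beta_\kappa$.
\end{enumerate}
\end{thm}

Thus for $(p,q,\kappa)=(1,3,9)$ and $a<0$, either there are no monopoles of large mass, or there are monopoles of a kind absent from the Donaldson--Segal picture. In the latter case the smooth convergence asked about in \cite[Question 3]{Li} fails.

\begin{rmk}
We do not construct any monopoles, and we do not decide which of (I) and (II) is false. Section \ref{sect:discussion} gives heuristic reasons to expect that it is (II), and that the missing terms come from holomorphic discs with boundary on $Q_i$.
\end{rmk}

\begin{rmk}
Several ingredients are classical. The manifolds are deformations of toric singularities in the sense of Altmann \cite{Alt}, and their torus invariant special Lagrangians go back to Goldstein \cite{Gold} and Gross \cite{Gross}. The change from $Q_1\sqcup Q_2$ to $Q_3$ is the transition through the Harvey--Lawson $T^2$-cone studied by Joyce \cite{Joyce}. It led him to weight a rational homology sphere by $|H_1|$, and his count is $p+q$ on both sides. What we add is a global example where the list of all cycles is complete, the computation of the Fueter weights, and the consequences for monopoles.
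\end{rmk}

\section{A family of AC Calabi--Yau 3-folds}\label{sect:manifolds}

\subsection{Complex geometry}

At each point of $\{x_1x_2x_3-uv=1\}$, either $uv\neq0$ or $x_1x_2x_3\neq0$. In both cases the nonzero coordinates have coprime weights of both signs. So $\C^*$ acts freely with closed orbits, and $M$ is smooth and affine.

Setting $u=1$ identifies $\{u\neq0\}$ with $\C^3$, and we call its origin $o$. We write $z=x_1x_2x_3=uv+1$, and on this chart we put
\[
\Omega=dx_1\wedge dx_2\wedge dx_3=dz\wedge d\log x_1\wedge d\log x_2 .
\]
The chart $\{v\neq0\}\simeq\C^3$ has coordinates $x_i(z-1)^{-n_i}$, in which $\Omega$ has the same expression. The two charts cover everything except the curve
\[
C_0=\{u=v=0\}\simeq\C^*,
\]
so $\Omega$ extends to a nowhere vanishing form on $M$.

The divisor $\{u=0\}$ is a line bundle over $C_0$, and its complement is contractible. By the Thom isomorphism, $H_k(M,\Z)\simeq H_{k-2}(C_0,\Z)$ for $k>0$, via intersection with this divisor. Hence $M$ is simply connected, $H_2\simeq H_3\simeq\Z$, and all higher homology vanishes. The class $H$ of the divisor generates $H^2(M,\Z)$.

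The torus $T=\{(t_1,t_2,t_3)\in U(1)^3:t_1t_2t_3=1\}$ acts on the $x_i$, preserving $z$ and $\Omega$. Its lattice is $\Lambda=\{\xi\in\Z^3:\sum\xi_i=0\}$, and its weights at $o$ are the coordinate functions $w_i(\xi)=\xi_i$. Put
\[
e_1=(0,1,-1),\quad e_2=(-1,0,1),\quad e_3=(1,-1,0),
\]
so that $e_1+e_2+e_3=0$ and $n=qe_1-pe_2$. The circle generated by $e_i$ fixes the $x_i$-axis $C_i\subset\C^3$. The circle generated by $n$ fixes $C_0$. In each case the normal weights are $\pm1$, and $T$ acts freely outside these four curves. If $K_1,K_2$ are the vector fields given by a basis of $\Lambda$, then
\begin{equation}\label{eqn:contraction}
\iota_{K_1}\iota_{K_2}\Omega=\pm dz .
\end{equation}

\subsection{The metrics}

We use two existence theorems.
\begin{itemize}
\item An isolated toric Gorenstein singularity admits a torus invariant Ricci-flat K\"ahler cone metric \cite{FOW}.
\item Let $M$ be a smooth affine deformation of a Calabi--Yau cone, of negative weight with respect to the Reeb field. Then every class in $H^2(M,\R)$ contains an AC Calabi--Yau metric asymptotic to the cone \cite[Thm.\ A]{CH2}.
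\end{itemize}

\begin{prop}
Every class in $H^2(M,\R)\simeq\R$ contains a $T$-invariant AC Calabi--Yau metric with holomorphic volume form $\Omega$. These metrics have a common asymptotic cone and depend smoothly on the class.
\end{prop}

\begin{proof}
Let $C=\{x_1x_2x_3=uv\}/\!/\C^*$. Setting $u=1$ and $v=z$ identifies its coordinate ring with the span of the monomials $x^k$, $k\in\Z^3$, such that
\[
k_i\geq0,\qquad k_i+\langle k,n\rangle\geq0\qquad(i=1,2,3).
\]
So $C$ is the toric variety of the cone over the polygon $\triangle+[0,n]$, where $\triangle$ is the standard simplex in the plane $\sum\xi_i=1$. The vector $n$ is primitive and has no zero entry, so it is not parallel to an edge of $\triangle$. Thus the polygon is a pentagon with primitive edges, and $C$ has an isolated Gorenstein singularity. Let $\xi$ be the Reeb field of its Ricci-flat cone metric.

Let $W=\C^5/\!/\C^*$ and $t=x_1x_2x_3-uv$. The fibre of $t:W\to\C$ over zero is $C$, and the other fibres are isomorphic to $M$. The big torus of $C$ acts on $W$ by
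\[
(x_1,x_2,x_3,u,v)\mapsto(\lambda_1x_1,\lambda_2x_2,\lambda_3x_3,u,\lambda_1\lambda_2\lambda_3v).
\]
A nonconstant invariant monomial on $\C^5$ restricts to a nonconstant monomial on $C$, so it has positive $\xi$-weight. The function $t$ has the same weight as $\Omega$, namely $3$. Approximating $\xi$ by rational vectors, we obtain $\C^*$-equivariant degenerations of $M$ to $C$ which contract $W$ to the apex, with the weight of $t$ bounded away from zero. Thus $M$ is a deformation of negative $\xi$-weight in the sense of \cite{CH2}, and the metrics exist.

They are obtained from AC reference forms by solving a Monge--Amp\`ere equation, and the solution is unique \cite[Thm.\ 3.1]{CH1}. Since $T$ acts on $W$ preserving $t$, the identification at infinity can be chosen equivariant and the reference forms invariant. Hence the solutions are $T$-invariant. Smooth dependence follows from uniqueness and the implicit function theorem in weighted H\"older spaces.
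\end{proof}

\subsection{The orbit space}

Let $\mu:M\to\Lambda^*\otimes\R\simeq\R^2$ be the moment map with $\mu(o)=0$. The function $\langle\mu,n\rangle$ is constant on $C_0$, and we call its value $a$.

Join $o$ to $C_0$ by a path which stays in $\{u\neq0\}$ and approaches its endpoint along $\{v=0\}$. Rotating it by the circle $n$ gives a 2-sphere of area $2\pi a$, suitably oriented. This sphere meets $\{u=0\}$ once transversally, so it generates $H_2(M,\Z)$. Thus $a$ is a linear coordinate on $H^2(M,\R)$, and we write $\omega_a$ for the corresponding metric.

\begin{prop}\label{prop:orbits}
The map $\pi=(\mu,z):M\to\R^2\times\C$ is proper, and its fibres are exactly the $T$-orbits. The orbits with nontrivial stabiliser lie over the three rays and the line
\[
\pi(C_i)=\R_{\geq0}\,w_i\times\{0\}\quad(i=1,2,3),\qquad
\pi(C_0)=\{\langle\mu,n\rangle=a\}\times\{1\}.
\]
\end{prop}

\begin{proof}
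On the cone, $\mu$ and $z$ are homogeneous of degrees 2 and 3. The zero set of $z$ is the toric boundary, which the full moment map sends to the boundary of the moment cone. The map $\mu$ is the projection of the full moment map along the interior vector $(1,1,1)$. So $\mu$ and $z$ vanish together only at the apex. By the AC condition, $r^{-2}|\mu|+r^{-3}|z|$ is bounded below for large radius $r$ on $M$. Hence $\pi$ is proper.

Each irreducible component of a fibre of $z$ is a smooth toric surface on which $\mu$ is proper. So $\mu$ identifies its quotient by $T$ with its moment polyhedron. There are three cases.
\begin{itemize}
\item For $z\neq0,1$ the fibre is $(\C^*)^2$, and the polyhedron is $\R^2$.
\item For $z=0$ the fibre is the union of the three coordinate planes of $\C^3$. Their images are the sectors spanned by pairs of the $w_i$.
\item For $z=1$ the fibre is $\{u=0\}\cup\{v=0\}$. The circle $n$ has opposite weights on $u$ and $v$, so the images are the two half-planes bounded by $\{\langle\mu,n\rangle=a\}$.
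\end{itemize}
In each case the polyhedra tile $\R^2$, and they meet along the images of the curves where the components meet.
\end{proof}

\section{Special Lagrangian cycles}

Let $a\neq0$. Since $\langle w_i,n\rangle=n_i$, the line $\{\langle\mu,n\rangle=a\}$ meets the ray $\R_{\geq0}w_i$ exactly when $a/n_i>0$. This gives $i=1,2$ when $a>0$, and $i=3$ when $a<0$. For these $i$ we define
\[
Q_i=\pi^{-1}\Big(\Big\{\frac{a}{n_i}\,w_i\Big\}\times[0,1]\Big).
\]
The orbits over $z=0$ and $z=1$ are circles, lying in $C_i$ and $C_0$ respectively. We call them the \emph{core circles}.

\begin{prop}\label{prop:exist}
Each $Q_i$ is a smooth embedded special Lagrangian lens space in the class $\gamma$, with $|H_1(Q_i,\Z)|=|n_i|$.
\end{prop}

\begin{proof}
Away from the core circles $\pi$ is a submersion. There $TQ_i$ lies in $\ker d\mu$ and contains the orbit directions, so $Q_i$ is Lagrangian. By \eqref{eqn:contraction}, $\im\Omega$ vanishes on it. We orient it by $\re\Omega$, and its volume is $4\pi^2$.

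Near the core circle in $C_0$, choose equivariant coordinates $(u,v,y)\in\C^2\times\C^*$. Here $n$ acts with weights $(1,-1,0)$, a complementary circle rotates only $y$, and $z-1=uv$. Substitute $v=-s\bar u$ with $s>0$, which makes $z$ real and at most 1. The Hessian of $\langle\mu,n\rangle$ along $C_0$ is an invariant Hermitian form, so
\[
\langle\mu,n\rangle-a=|u|^2\big(A_1-A_2s^2+O(|u|^2)\big),
\]
where $A_1,A_2$ are positive functions of $|y|$, and the bracket is smooth in $(u,s,|y|)$. The other component of $\mu$ has nonzero derivative in $|y|$. By the implicit function theorem, $Q_i$ is a smooth graph
\[
v=-s(u)\bar u,\qquad |y|=\rho(u).
\]
The same argument applies near $C_i$, with coordinates $(x_ix_j,x_k,x_i)$ for $\{i,j,k\}=\{1,2,3\}$.

Thus $Q_i$ is a union of two solid tori with meridians $e_i$ and $n$. Since $w_i:\Lambda\to\Z$ is onto with kernel $\Z e_i$, we get $H_1(Q_i,\Z)=\Lambda/\langle e_i,n\rangle\simeq\Z/n_i$. Finally, $Q_i$ meets $\{u=0\}$ transversally in one core circle, which generates $H_1(C_0,\Z)$. So $[Q_i]$ generates $H_3(M,\Z)$, and it equals $\gamma$ because its period is positive.
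\end{proof}

The next argument extends to currents the familiar fact that moment maps are constant on compact connected special Lagrangians (see for instance \cite[Lem.\ 3.1]{Yuan} for surfaces).

\begin{prop}\label{prop:classify}
For $a\neq0$, every special Lagrangian cycle in $(M,\omega_a)$ is a combination of the $Q_i$ with nonnegative integer coefficients.
\end{prop}

\begin{proof}
Let $Q$ be such a cycle.

\textbf{Step 1: tangent planes.} Let $g$ be a component of $\mu$, with Hamiltonian vector field $K$. Then $\nabla g=\pm JK$, and $\mathcal L_{JK}\Omega=i\mathcal L_K\Omega=0$. A calibrated plane $\Pi$ maximises $\re\Omega$ on the Grassmannian, so for any vector field $Y$ we have
\[
\mathrm{div}_\Pi Y=(\mathcal L_Y\re\Omega)(\Pi).
\]
In particular $\mathrm{div}_\Pi\nabla g=0$. As $Q$ is stationary and compactly supported, the vector field $g\nabla g$ gives
\[
\int|\nabla^Qg|^2\,d\|Q\|=0 .
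\]
So $d\mu$ vanishes on almost every tangent plane. These planes are Lagrangian, so they contain $K_1$ and $K_2$. By \eqref{eqn:contraction}, $\im dz$ also vanishes on them. Thus the differential of
\[
G=(\mu,\im z):M\to\R^3
\]
vanishes on almost every tangent plane of $Q$.

\textbf{Step 2: decomposition.} It follows that $Q\llcorner(\varphi\circ G)$ is closed for every smooth function $\varphi$ on $\R^3$. By bounded convergence, $Q\llcorner G^{-1}(B)$ is closed for every Borel set $B$. This is a calibrated integral cycle, so its mass is a period of $\re\Omega$, and lies in $4\pi^2\Z$. The finite measure $G_*\|Q\|$ therefore takes values in $4\pi^2\Z$, so it is a finite sum of atoms. We may now assume that $Q$ is supported in one fibre of $G$.

\textbf{Step 3: a single fibre.} By Prop.\ \ref{prop:orbits}, this fibre is the preimage of a line $\{\mu_0\}\times\{\im z=y_0\}$. It contains at most two non-free orbits, each of dimension at most one, and these carry no mass. Removing them leaves a disjoint union of smooth 3-manifolds of the form $T\times(\text{open interval})$. By the constancy theorem \cite[4.1.31]{Fed}, $Q$ is a constant integer multiple of each of them. The multiple is zero when the interval is unbounded.

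A bounded interval occurs only if $y_0=0$ and the orbits over $z=0$ and $z=1$ are both non-free. This means that $\mu_0$ lies on one of the rays and on the line. Then $Q$ is a multiple of $Q_i$, and the multiple is nonnegative because $Q$ is calibrated.
\end{proof}

This proves item 1 of Theorem \ref{mainthm}.

\section{The Fueter weights}

In this section $Q$ denotes one of the $Q_i$, and cohomology has integer coefficients.

\subsection{Singular abelian monopoles}

\begin{lem}\label{lem:linebundles}
Restriction $H^2(M\setminus Q)\to H^2(\Sigma)$ is an isomorphism, and both groups are $\Z^2$. The classes with $\delta\beta=\gamma$ correspond to the line bundles of degree one on the 2-spheres linking $Q$. They form a torsor over $H^2(M)=\Z H$. Moreover $H^1(M\setminus Q)=H^1(\Sigma)=0$.
\end{lem}

\begin{proof}
The intersection form on $H_3(M)=\Z$ is skew, hence zero, and $H^3(M)$ is torsion free. So $H^3_c(M)\to H^3(M)$ vanishes. Also $H^1(M)=0$ and $H^2_c(M)\simeq H_4(M)=0$. The long exact sequences of $(M,M\setminus Q)$ and $(M,\Sigma)$ give the vanishing of $H^1$, together with the exact rows
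\[
\begin{array}{ccccccccc}
0&\to&H^2(M)&\to&H^2(M\setminus Q)&\xrightarrow{\ \deg\ }&\Z&\to&0\\
&&\|&&\downarrow&&\downarrow\\
0&\to&H^2(M)&\to&H^2(\Sigma)&\xrightarrow{\ \delta\ }&H_3(M)&\to&0 .
\end{array}
\]
The right vertical map sends $1$ to $[Q]=\gamma$, so it is an isomorphism.
\end{proof}

We write $L$ for the line bundle on $M\setminus Q$ determined by $\beta$. The following Hodge theory construction is of a standard type (compare \cite{Hit,Ol}). We include it to show that the second piece of Donaldson--Segal data imposes no condition.

\begin{lem}\label{lem:abelian}
Up to gauge, $L$ carries a unique singular abelian monopole of class $\beta$. That is, there is a unique connection whose curvature $F$ satisfies
\[
dF=2\pi Q,\qquad F\wedge\omega^2=0,\qquad F\wedge\re\Omega=*d\phi
\]
as currents, for some function $\phi$, and is asymptotic to the harmonic form on $\Sigma$ in the class $2\pi\beta$.
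\end{lem}

\begin{proof}
We use two facts from \cite[Appendix]{Li}. First, the Hodge Laplacian on 1-forms is an isomorphism $C^{k+2,\alpha}_{\nu+2}\to C^{k,\alpha}_\nu$ for $-6<\nu<-2$. Second, since $H^2_c(M)=0$, a closed and coclosed 2-form which is $o(r^{-2})$ must vanish.

Choose a current $F_1$ with $dF_1=2\pi Q$, which represents $2\pi c_1(L)$ on $M\setminus Q$ and equals the pullback of the harmonic form near infinity. Then $d^*F_1=O(r^{-3-\epsilon})$ for some $\epsilon>0$. Using a local parametrix and the first fact, solve $\Delta b=d^*F_1$ with $b=O(r^{-1-\epsilon})$. The function $d^*b$ is harmonic and decays, so it vanishes. Hence $F=F_1-db$ satisfies $dF=2\pi Q$ and $d^*F=0$.

Since $Q$ is Lagrangian, the contraction $\Lambda_\omega Q$ vanishes, so $\Delta(\Lambda_\omega F)=2\pi d^*\Lambda_\omega Q=0$. Therefore $\Lambda_\omega F=0$. Write $F=F^{1,1}+F'$ by type, so that $*F=(F'-F^{1,1})\wedge\omega$, and put $\eta=*(F\wedge\re\Omega)$.

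From $d{*F}=0$ and $dF\wedge\omega=0$ we get $d(F'\wedge\omega)=0$. As $F'\wedge\omega$ is a nonzero constant multiple of $\eta\wedge\re\Omega$, this says that $d\eta$ has type $(1,1)$. From $dF\wedge\im\Omega=0$ we get $d^*J\eta=0$, which says that $d\eta$ is primitive. A closed primitive $(1,1)$-form is coclosed, and $d\eta=O(r^{-3})$. By the second fact $d\eta=0$, and so $\eta=d\phi$.

Conversely, the same type decomposition shows that any solution is coclosed. The second fact then gives uniqueness of $F$. The curvature determines the connection up to gauge, since $H_1(M\setminus Q)=0$ by Lemma \ref{lem:linebundles}.
\end{proof}

\subsection{Fueter sections of charge one}\label{sect:fueter}

The moduli space of framed charge one monopoles on $\R^3$ is $\R^3\times S^1$ \cite{AH}. The first factor is the centre. The second is the choice of an identification, over the sphere at infinity, between the complement of $\Phi$ in the adjoint bundle and the given Dirac bundle $L^2$. For the standard monopole, that complement is the tangent bundle of the sphere.

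Let $S\to Q$ be the boundary of a small tubular neighbourhood, and let $V$ be its vertical tangent bundle, viewed as a complex line bundle. Both $V$ and $L^2$ have degree two on the fibres. So there is a line bundle $\mathcal T\to Q$, unique up to isomorphism, with
\begin{equation}\label{eqn:framing}
L^2|_S\simeq V\otimes\mathcal T .
\end{equation}
The monopole bundle over $Q$ is the fibre product of the normal bundle $NQ\simeq T^*Q$ with the unit circle bundle of $\mathcal T$. The abelian monopole supplies a connection on $\mathcal T$, whose precise form will not matter.

\begin{lem}\label{lem:fueter}
If $\mathcal T$ is nontrivial, the monopole bundle has no continuous section. If $\mathcal T$ is trivial, it has exactly one Fueter section up to constant gauge transformations of $L$.
\end{lem}

\begin{proof}
The first statement is clear. Suppose $\mathcal T$ is trivial, and let $b$ be its connection form in some trivialisation. Since $H^1(Q)=0$, a section is a pair $(\sigma,\theta)$ consisting of a 1-form and a real function, with $\theta$ defined modulo $2\pi$. The fibre is the flat hyperk\"ahler manifold $\mathbb H/\Z$, so the Fueter equation $\sum I_j\nabla_js=0$ becomes
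\[
d^*\sigma=0,\qquad *d\sigma+d\theta=b,
\]
up to a constant rescaling of $\sigma$. There are no harmonic 1-forms on $Q$. By the Hodge decomposition of $b$, there is a solution, $\sigma$ is unique, and $\theta$ is unique up to a constant. The constants are the action of the constant gauge transformations.
\end{proof}

The linearised operator is $d+d^*$. Its kernel and cokernel are the constants, which correspond to the stabiliser of the abelian monopole. So the Fueter section is nondegenerate and has weight $\pm1$.

\subsection{Computation of the framing bundle}

We use the following fact \cite{HY}. On a connected $T$-manifold with $H^1=0$, the action lifts to every line bundle, and the lift is unique up to a character $\chi\in\Lambda^*$. This applies to $\Sigma$, to $M\setminus Q$ and to $Q$.

Fix $\beta$ with $\delta\beta=\gamma$, and lift the action to $L^2$. For $j=1,2,3$, let $l_j$ be the weight of the circle $e_j$ on $L^2$ over the end of $C_j$. Let $l_\pm$ be the weights of the circle $n$ over the two ends of $C_0$. These numbers can be read off on $\Sigma$, so they do not depend on which $Q_i$ is used.

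Take $Q=Q_i$. The weights are locally constant along $C_j\setminus Q$, for $j=0,\dots,3$. At a point of a core circle in $C_j$, the stabiliser rotates the linking 2-sphere once. Its two poles lie on $C_j$, one on each side of the core circle. For an equivariant line bundle on this sphere, the difference of the weights at the poles is the degree, up to a sign fixed by orientations. Hence
\[
|l_+-l_-|=2,
\]
and the weight on the component of $C_i\setminus Q$ containing $o$ is $l_i\mp2$. At $o$ the three weights add up to zero, because $\sum e_j=0$. So $l_1+l_2+l_3=\pm2$.

This sum is independent of $i$ and of the lift. It is also independent of $\beta$, since for a bundle defined on all of $M$ the corresponding sum is zero. Reversing our sign convention for weights if necessary, we may assume
\[
l_1+l_2+l_3=2 .
\]

We call the lift \emph{normalised} if $l_+=-l_-$. Such lifts exist, since $n$ is primitive. Two of them differ by a character with $\chi(n)=0$, and for these characters
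\[
\big(\chi(e_1),\chi(e_2),\chi(e_3)\big)\in\Z\cdot(p,q,-p-q).
\]
Therefore the integer
\[
\kappa(\beta)=ql_1-pl_2,
\]
computed in any normalised lift, depends only on $\beta$.

\begin{prop}\label{prop:weights}
The map $\beta\mapsto\kappa(\beta)$ is a bijection from $\{\beta:\delta\beta=\gamma\}$ to the odd integers. The bundle $\mathcal T\to Q_i$ is trivial if and only if $l_i\equiv1\pmod{n_i}$ in a normalised lift, and this is equivalent to $(\ast_i)$.
\end{prop}

\begin{proof}
\textbf{The bijection.} Twisting a lift by $\chi$ changes $ql_1-pl_2$ by $\chi(n)$, since $n=qe_1-pe_2$. A lift induced from $L$ has even weights. To normalise it we must twist by a character with $\chi(n)$ odd, so $\kappa$ is odd.

Lift the action to the line bundle of the divisor $\{u=0\}$ so that its canonical section is invariant. Its weights are then zero along $C_1,C_2,C_3$, and $\pm1$ along $C_0$. Replacing $\beta$ by $\beta+H$ therefore shifts both $l_+$ and $l_-$ by $\pm2$. After renormalising, $\kappa$ changes by $\mp2$. By Lemma \ref{lem:linebundles}, $\kappa$ is a bijection.

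\textbf{The framing bundle.} Choose $S$ to be $T$-invariant. Then \eqref{eqn:framing} makes $\mathcal T$ an equivariant line bundle. At the poles of a linking sphere over a core circle, $V$ has weights $1$ and $-1$. Since $V$ and $L^2$ have the same degree, the difference of their weights is the same at the two poles.

Over the core circle in $C_i$, the weights of $L^2$ are $l_i$ and $l_i-2$, so $\mathcal T$ has weight $l_i-1$. Over the core circle in $C_0$, the weights of $L^2$ are $1$ and $-1$, so $\mathcal T$ has weight $0$.

The orbit space of $Q_i$ is an interval, so an equivariant line bundle on $Q_i$ is determined by these two weights. Every lift of the action to the trivial bundle is given by a character. Thus $\mathcal T$ is trivial if and only if there is a character with
\[
\chi(n)=0,\qquad\chi(e_i)=l_i-1 .
\]
By the description of such characters above, this means $n_i\mid l_i-1$.

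\textbf{The congruences.} We have
\[
\kappa\equiv ql_1\ (\mathrm{mod}\ p),\qquad
\kappa\equiv-pl_2\ (\mathrm{mod}\ q),\qquad
\kappa\equiv q(2-l_3)\ (\mathrm{mod}\ p+q).
\]
In each case the coefficient of $l_i$ is invertible. So $l_i\equiv1\pmod{n_i}$ is equivalent to $(\ast_i)$.
\end{proof}

Lemmas \ref{lem:abelian} and \ref{lem:fueter} and Prop.\ \ref{prop:weights} prove item 2 of Theorem \ref{mainthm}.

\section{Consequences for monopoles}\label{sect:monopoles}

\subsection{Failure of smooth convergence}

The class which obstructs Fueter sections also obstructs the $SU(2)$-bundle itself.

\begin{lem}\label{lem:extension}
Let $U$ be a tubular neighbourhood of $Q$, with boundary $S$. If $(L\oplus L^{-1})|_S$ extends to a vector bundle over $\bar U$, then $\mathcal T$ is trivial.
\end{lem}

\begin{proof}
The normal bundle of $Q$ is trivial, so $S\simeq S^2\times Q$. Write $c_1(L|_S)=h+\alpha$, where $h$ generates $H^2(S^2)$ and $\alpha\in H^2(Q)$. Since $c_1(V)=2h$, we have $c_1(\mathcal T)=2\alpha$. Then
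\[
c_2(L\oplus L^{-1})=-(h+\alpha)^2=-h\cup c_1(\mathcal T)\ \in\ H^4(S)\simeq H^2(S^2)\otimes H^2(Q).
\]
If the bundle extends, this class comes from $H^4(\bar U)=H^4(Q)=0$. So $c_1(\mathcal T)=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mainthm:monopoles}]
Write $Q=Q_i$. By Prop.\ \ref{prop:weights}, $\mathcal T$ is nontrivial.

\textbf{Item 1.} Suppose that $\Phi$ has no zero on $M\setminus U$. Its eigenlines split the rank two bundle associated with $P$ as $L'\oplus(L')^{-1}$ over $M\setminus U$, with $c_1(L')|_\Sigma=\beta$. By Lemma \ref{lem:linebundles}, $L'\simeq L$. Since $P$ is defined over $\bar U$, this contradicts Lemma \ref{lem:extension}.

\textbf{Item 2.} We recall from \cite[\S\S1.2, 2.3]{Li} that $\int_M|\nabla\Phi|^2=Cm$, with $C$ depending only on $\beta$ and $\Omega$, and that
\[
0\leq m^2-|\Phi|^2(y)\leq C\int_M d(x,y)^{-4}|\nabla\Phi|^2(x)\,dvol(x).
\]
By item 1, $\Phi$ has a zero $x_0$ with $\mathrm{dist}(x_0,Q)\geq2\epsilon$. Let $\mathcal F=\sup_{B(x_0,\epsilon)}|F|$ and $\rho=\min(\epsilon,m/(4\mathcal F))$. The monopole equation gives $|\nabla\Phi|\leq\sqrt2\,|F|$, so $|\Phi|\leq m/2$ on $B(x_0,\rho)$. Integrating the displayed inequality over this ball, we obtain
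\[
m^2\rho^6\leq C\rho^2\int_M|\nabla\Phi|^2\leq Cm\rho^2 .
\]
Thus $\rho\leq Cm^{-1/4}$. For large $m$ this forces $\rho<\epsilon$, and then $\mathcal F\geq cm^{5/4}$.

\textbf{Item 3.} Let $K\subset M\setminus Q$ be a compact deformation retract with $S$ as a boundary component. Smooth convergence to the abelian monopole implies that $\Phi$ is eventually nowhere zero on $K$. It also implies that the Chern forms of the eigenline bundles $L'$ converge on $K$ to that of $L$. By Lemma \ref{lem:linebundles}, $H^2(K)$ is torsion free, so $L'\simeq L$ on $K$ far enough along the sequence. This again contradicts Lemma \ref{lem:extension}.
\end{proof}

\subsection{A selection rule at finite mass}

The same congruences govern monopoles of every mass. The torus acts on the moduli space of monopoles of class $\beta$. It is connected, so it fixes every isolated point.

\begin{prop}\label{prop:selection}
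Let $a\in\R$ and $m>0$ be arbitrary. Suppose that the gauge equivalence class of a monopole of class $\beta_\kappa$ is fixed by $T$. Then $T$ acts on its adjoint bundle, the induced lift to $L^2$ at infinity is normalised, and $l_j=1$ for some $j$. In particular, at least one of $(\ast_1),(\ast_2),(\ast_3)$ holds.
\end{prop}

\begin{proof}
Since $\int|\nabla\Phi|^2>0$, the stabiliser of the monopole is $\{\pm1\}$. Indeed, a larger stabiliser would make $\Phi$ a bounded harmonic function times a parallel section, and then $\Phi$ would be parallel. So a central extension of $T$ by $\{\pm1\}$ acts on $P$, and $T$ acts on the adjoint bundle, preserving $\Phi$.

Near infinity the adjoint bundle is $\R\Phi\oplus L^2$. It is defined on all of $M$, so the absolute value of its rotation weight is constant along each connected curve $C_j$. Along $C_0$ this gives $|l_+|=|l_-|$. As $l_+\neq l_-$, the lift is normalised.

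At $o$, the adjoint bundle is the sum of a trivial line and a character $\chi$, with $\chi(e_j)=\pm l_j$. Hence $\pm l_1\pm l_2\pm l_3=0$ for some choice of signs. Since $l_1+l_2+l_3=2$, some subset of the $l_j$ has sum 1. This subset has one or two elements, and in either case one of the $l_j$ equals 1. Now apply Prop.\ \ref{prop:weights}.
\end{proof}

For example, take $(p,q,\kappa)=(3,4,3)$. Then for every $a$ and every mass, the moduli space has no isolated points, although the class $\gamma$ contains smooth rigid special Lagrangians for all $a\neq0$.

\section{Discussions}\label{sect:discussion}

This section is heuristic, and nothing above depends on it. We describe a correction of the Donaldson--Segal count which removes the jump in our examples.

The core circle of $Q_i$ in $C_i$ bounds a holomorphic disc $D_i\subset C_i$ centred at $o$. This is the disc familiar from the work of Aganagic--Vafa \cite{AV}. Consider a $T$-invariant monopole of large mass with weights $l=(l_1,l_2,l_3)$, concentrating along $Q_i$. Along $D_i$ its adjoint bundle has weight $l_i$, whereas its abelian limit has weight $l_i-2$. In the normal 4-planes to $D_i$, the two are reconciled by a circle invariant instanton of charge
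\[
\tfrac14\big(l_i^2-(l_i-2)^2\big)=l_i-1 .
\]
So we expect $l_i\geq1$, and we expect the monopole to bubble along $D_i$ with multiplicity $l_i-1$. Near the boundary of the disc, the phase of the Fueter section should wind and its centre should develop a logarithmic spike, as for strings ending on branes \cite{CM}. The Donaldson--Segal configurations are the case $l_i=1$.

This suggests counting the pairs $(l,i)$ such that $Q_i$ exists, $l$ satisfies the selection rule of Prop.\ \ref{prop:selection}, and $l_i\geq1$. If one entry of $l$ equals 1, then the other two have sum 1, so exactly one of them is positive. Each admissible $l$ therefore has exactly two indices with $l_i\geq1$. The number of these lying in $\{1,2\}$ has the same parity as the number lying in $\{3\}$. Hence the corrected count is the same modulo two for $a>0$ and $a<0$.

For $(p,q,\kappa)=(1,3,9)$, the only admissible weights are $l=(1,-6,7)$. The configuration on the sphere $Q_1$ should then continue through $a=0$ to a monopole along $Q_3$, carrying six instantons along $D_3$.

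\begin{Question}
Do these monopoles exist on $M_{1,3}$ for $a<0$ and large mass? By Theorem \ref{mainthm:monopoles}, they could not converge smoothly to their abelian limit away from $Q_3$.
\end{Question}

\begin{Question}
On a general Calabi--Yau 3-fold, can one obtain an invariant by counting special Lagrangians together with holomorphic curves having boundary on them? The boundary should be Poincar\'e dual to $\pm c_1(\mathcal T)$. Is there a similar correction for $G_2$-monopoles, from associative submanifolds with boundary on the coassociative cycle?
\end{Question}

\end{document}
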